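\documentclass[11pt,a4paper]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\T}{\mathbb T}
\newcommand{\eps}{\varepsilon}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cU}{\mathcal U}
\newcommand{\fe}{\mathfrak e}
\newcommand{\dk}{\,d^*k}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\dv}{div}
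\DeclareMathOperator{\supp}{supp}

\begin{document}
\title{The second order energy of dilute Bose gases\\ with arbitrary repulsive potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove the Lee-Huang-Yang formula, as a lower and as an upper bound, for every even potential $v\ge0$ with finite scattering length. No decay rate, integrability or radial symmetry is assumed. We also allow the range of $v$ to be comparable to the healing length. Then Bogoliubov's second order formula holds if the constant function is a strictly stable minimizer of a nonlocal Gross-Pitaevskii functional, and already the leading term fails if the constant is not a minimizer.
\end{abstract}

\tableofcontents

\section{Introduction}
Let $v:\R^3\to[0,\infty]$ be measurable and even. For $N$ bosons in a cube $\Lambda$ of side $L$ we consider
\[
H_N=\sum_{i=1}^N-\Delta_i+\sum_{i<j}v(x_i-x_j).
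\]
Let $E(N,L)$ be the infimum of the quadratic form of $H_N$ over normalized symmetric functions in $H^1_0(\Lambda^N)$. The ground state energy density is
\[
e(\rho)=\lim_{L\to\infty}L^{-3}E(\lfloor\rho L^3\rfloor,L).
\]
We do not discuss the existence of this limit for the most singular potentials. All our statements hold for both the upper and the lower limit. The \emph{scattering length} $a$ is given by
\begin{equation}\label{eq:a}
4\pi a=\inf_{w\in\dot H^1(\R^3)}\int|\nabla w|^2+\tfrac12v(1-w)^2 ,
\end{equation}
and we always assume $0<a<\infty$.

\begin{theorem}\label{thm:fixed}
For every such potential, as $\rho\to0$,
\begin{equation}\label{eq:LHY}
e(\rho)=4\pi a\rho^2\Big(1+\frac{128}{15\sqrt\pi}\sqrt{\rho a^3}+o\big(\sqrt{\rho a^3}\big)\Big).
\end{equation}
\end{theorem}

This is a special case of a result in which $v$ may vary with $\rho$. Its starting point is the bound
\begin{equation}\label{eq:BFS}
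e(\rho)\ge4\pi a\rho^2\big(1-C\sqrt{\rho a^3}-C\rho aR^2\big)
\end{equation}
of Brietzke, Fournais and Solovej \cite{BFS}, valid for all radial $v$ of range $R$. We determine how the energy depends on the potential when $\rho aR^2$ is of order one.

Let $\omega$ be the minimizer in \eqref{eq:a}. Then $g=-2\Delta\omega$ is an even positive measure of mass $8\pi a$, see Section~\ref{sec:scat}. Let $\nu_{v,\rho}$ be the image of $g/(8\pi a)$ under $x\mapsto\sqrt{8\pi\rho a}\,x$. This probability measure describes the interaction on the scale of the healing length.

\begin{definition}
A sequence $(v_j,\rho_j)$ is \emph{dilute with profile $\nu$} if $\rho_ja_j^3\to0$ and $\nu_{v_j,\rho_j}$ converges weakly to a probability measure $\nu$. For $0\le\kappa<1$ we call $\nu$ \emph{$\kappa$-stable} if
\[
\cE_\kappa(\psi):=(1-\kappa)\int|\nabla\psi|^2+\tfrac12\big\la\psi^2-1,\nu*(\psi^2-1)\big\ra\ge0
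\]
for all real $\psi\in1+C_c^\infty(\R^3)$. We say \emph{stable} for $0$-stable, and \emph{strictly stable} for $\kappa$-stable with some $\kappa>0$. For stable $\nu$ we set
\[
I(\nu)=\frac12\int\Big(\sqrt{k^4+2k^2\hat\nu(k)}-k^2-\hat\nu(k)+\frac{\hat\nu(k)^2}{2k^2}\Big)\frac{dk}{(2\pi)^3}.
\]
\end{definition}

\begin{theorem}\label{thm:main}
Let $(v_j,\rho_j)$ be dilute with profile $\nu$. Omitting the index $j$, the following holds as $j\to\infty$.
\begin{enumerate}
\item[(i)] If $\nu$ is strictly stable, then
\begin{equation}\label{eq:main}
e(\rho)=4\pi a\rho^2+(8\pi\rho a)^{5/2}\big(I(\nu)+o(1)\big).
\end{equation}
\item[(ii)] If $\nu$ is stable, then \eqref{eq:main} holds as an upper bound, and $e(\rho)/(4\pi a\rho^2)\to1$.
\item[(iii)] If $\nu$ is not stable, then $\limsup e(\rho)/(4\pi a\rho^2)<1$.
\end{enumerate}
Formula \eqref{eq:LHY} holds along the sequence if and only if $\nu=\delta_0$.
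\end{theorem}

A fixed potential has profile $\delta_0$, so Theorem~\ref{thm:fixed} follows. For the class of potentials in \eqref{eq:BFS} we obtain the optimal range of validity. Let $\sigma_r$ be the uniform probability measure on the sphere of radius $r$, and let $r_*=\sup\{r:\sigma_r\text{ is stable}\}$.

\begin{corollary}\label{cor:range}
We have $\sqrt6\le r_*\le2\pi$. Consider radial potentials of range $R$.
\begin{enumerate}
\item[(i)] If $r<r_*$, then \eqref{eq:main} holds with $\nu=\nu_{v,\rho}$ as $\rho a^3\to0$, uniformly in $8\pi\rho aR^2\le r^2$.
\item[(ii)] If $r>r_*$, there is a sequence with $\rho a^3\to0$ and $8\pi\rho aR^2\le r^2$ along which $\limsup e(\rho)/(4\pi a\rho^2)<1$.
\item[(iii)] There is a universal $c>0$ such that $e(\rho)\ge4\pi a\rho^2(1+4\sqrt{\rho a^3})$ whenever $\rho aR^2\le c$.
\end{enumerate}
\end{corollary}

\begin{remark}
Since $I$ is bounded, (i) shows that the last term in \eqref{eq:BFS} can be deleted at small $\rho a^3$ throughout the range $8\pi\rho aR^2\le r^2<r_*^2$. By (ii) it cannot be deleted beyond $r_*$.
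\end{remark}

\begin{remark}
We give no rate for the $o(1)$ terms, so the power law errors known for rapidly decaying potentials are not reproduced. For a profile that is stable but not strictly stable, the second order lower bound remains open. Among the dilations of a given measure there is at most one such profile, by Lemma~\ref{lem:stab}(b).
\end{remark}

Formula \eqref{eq:LHY} is due to Lee, Huang and Yang \cite{LHY}, and the integral $I$ goes back to Bogoliubov \cite{Bog}. The leading term was established by Dyson \cite{Dy} and by Lieb and Yngvason \cite{LY}. The second term was obtained for soft potentials in \cite{GS,BS}.

The lower bound in \eqref{eq:LHY} was proved by Fournais and Solovej \cite{FS1,FS2}. The paper \cite{FS2} treats radial potentials, hard cores included, with $\int_{|x|>R}v\le CR^{-1-\gamma}$ for some $\gamma>0$. It also allows ranges for which $\rho aR^2$ is bounded by a positive power of $\rho a^3$. In its Section~1.2 it raises the possibility that finiteness of $a$ suffices, which Theorem~\ref{thm:fixed} confirms. Reichmann and Triay \cite{RT} removed radial symmetry in the Gross-Pitaevskii regime, for integrable potentials with the same decay.

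Upper bounds were proved in \cite{YY,BCS} for regular potentials, and to third order in \cite{BOSS}. Basti, Brooks, Cenatiempo, Olgiati and Schlein recently treated hard spheres \cite{BBCOS1} and then all fixed even potentials of compact support \cite{BBCOS2}. For confined mean-field systems, Bogoliubov's formula is known when the minimizer is unique and non-degenerate \cite{LNSS}. The loss of minimality of the constant for nonlocal Gross-Pitaevskii functionals is studied in \cite{LN}.

Our proofs use none of these energy bounds, but they borrow several ideas. For the lower bound we complete a square in the potential energy, as in \cite{BFS,FS1}, and then a square in the kinetic energy, in the spirit of \cite{Br}. A Schr\"odinger inequality of the type in \cite{HO} excludes high local densities. Instead of localizing the particles to boxes, we localize the values of the smoothed density, which separates the nonlinear problem from the fluctuations.

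For the upper bound we use a Jastrow state, cf.\ \cite{BCGOPS}, with a long-range factor of the kind proposed in \cite{RC}. We regard its square as a classical Gibbs measure. That measure is controlled by a Poincar\'e inequality, which comes from the Bochner identity of \cite{KL,BCDP}. The usefulness of positive definiteness in that identity was observed in \cite{KKO}.

\paragraph{Notation.}
We write $d^*k=(2\pi)^{-3}dk$ and $G(x)=1/(4\pi|x|)$. A \emph{state} is a real normalized symmetric function $\Psi\in H^1_0(\Lambda^N)$, extended by zero. The symbols $\Prob$ and $\E$ then refer to the probability density $\Psi^2$ of $X=(x_1,\dots,x_N)$. Before Section~\ref{sec:upper}, the constants $C$ are universal. The constants $C_*,c_*>0$ may depend on all parameters that are fixed before the dilute limit is taken, but not on $N$ or $L$.

\paragraph{Organization of the paper.}
Section~\ref{sec:simple} reduces Theorem~\ref{thm:main} to bounded potentials of compact support. Section~\ref{sec:scat} collects facts on scattering and stability and proves Corollary~\ref{cor:range}. In Section~\ref{sec:red} we pass to states of bounded local density, whose energy is estimated in Sections~\ref{sec:high} and~\ref{sec:bog}. The lower bound is completed in Section~\ref{sec:lower}, and the upper bounds are proved in Section~\ref{sec:upper}.

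\section{The simplified result}\label{sec:simple}
We choose the unit of length so that $8\pi\rho a=1$, and put $\eps=8\pi a=1/\rho$. In any units, $\eps=(8\pi)^{3/2}\sqrt{\rho a^3}$. Formula \eqref{eq:main} becomes $e=\frac1{2\eps}+I(\nu)+o(1)$.

\begin{assumption}\label{ass}
We are given a sequence of bounded, compactly supported, even potentials $v\ge0$ with $8\pi a=\eps\to0$. The probability densities $\nu_\eps:=g/\eps$ converge weakly to a probability measure $\nu$.
\end{assumption}

No uniformity of the bounds or of the supports is required. The assumption is in force from Section~\ref{sec:red} on, and $o(1)$ refers to $\eps\to0$.

\begin{theorem}\label{thm:lower}
Under Assumption~\ref{ass}, if $\nu$ is strictly stable, then
\[
\liminf_{L\to\infty}L^{-3}E(\lfloor L^3/\eps\rfloor,L)\ge\frac1{2\eps}+I(\nu)-o(1).
\]
\end{theorem}

\begin{theorem}\label{thm:upper}
Under Assumption~\ref{ass}, let $L\ge\eps^{-10}$ and $N\le(1-\eps^2)L^3/\eps$ depend on $\eps$ in any way. If $\nu$ is stable, then
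\[
L^{-3}E(N,L)\le\frac1{2\eps}+I(\nu)+o(1).
\]
If $\nu$ is not stable, then $\limsup\eps L^{-3}E(N,L)<\frac12$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Changing $a$ or $\rho$ by a factor $1+O(\eps^2)$ affects neither the profile nor the assertions. By Lemma~\ref{lem:approx} below, we can replace $v_j$ by a truncation $v_j^{(n_j)}\le v_j$ so that $a_j$ changes by such a factor and the profile is unchanged. Theorem~\ref{thm:lower} then gives the lower bound in (i).

For the upper bounds, first fix arbitrary $L_j\ge2\eps_j^{-10}$ and let $E_j=E(\lfloor\rho_jL_j^3\rfloor,L_j)$. Then take $n_j$ so large that, in addition, the truncated energy is at least $\min\{E_j,\eps_j^{-2}L_j^3\}-1$. Apply Theorem~\ref{thm:upper} in the units belonging to the density $(1+2\eps_j^2)\rho_j$. As the $L_j$ were arbitrary, we obtain (iii) and the upper bounds in (i) and (ii).

If $\nu$ is stable and $s<1$, then $(v_j,s^2\rho_j)$ has a strictly stable profile by Lemma~\ref{lem:stab}(b). Since $e$ is non-decreasing, (i) gives $\liminf e(\rho)/(4\pi a\rho^2)\ge s^4$. This completes (ii). The last assertion follows from (i)--(iii) and Lemma~\ref{lem:stab}(c).
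\end{proof}

\section{The scattering length and the profile}\label{sec:scat}
For bounded $v$ of compact support the following facts are standard, see e.g.\ \cite{RT}. The minimizer $\omega$ is even and $C^1$, and
\begin{equation}\label{eq:scat}
0\le\omega<1,\qquad g=v(1-\omega),\qquad\omega=\tfrac12G*g,\qquad\int g=8\pi a.
\end{equation}
By the maximum principle, $\omega$ increases with $v$. For general $v$ let $v^{(n)}=\min\{v,n\}1_{\{|x|\le n\}}$.

\begin{lemma}\label{lem:approx}
As $n\to\infty$ we have $a^{(n)}\nearrow a$ and $E^{(n)}(N,L)\nearrow E(N,L)$. Moreover, $g$ is a positive measure of mass $8\pi a$, and $g^{(n)}\to g$ weakly.
\end{lemma}

\begin{proof}
The $\omega^{(n)}$ increase and are bounded in $\dot H^1$. By Fatou's lemma their limit has energy at most $4\pi\lim a^{(n)}\le4\pi a$. It is therefore the minimizer $\omega$, which is unique by strict convexity, and $a^{(n)}\to a$. The same argument with Rellich's theorem gives the convergence of $E^{(n)}$.

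It follows that $g^{(n)}\to g$ vaguely, and that $g\ge0$ has mass at most $8\pi a$. By Newton's theorem, $\int\min\{1,r/|y|\}g^{(n)}(dy)$ is $8\pi r$ times the mean of $\omega^{(n)}$ over $|x|=r$. So it increases in $n$. It equals $8\pi a^{(r)}$ at $n=r$, and its limit is at most the mass of $g$. Letting $r\to\infty$ shows that no mass is lost.
\end{proof}

Write $I(\nu)=\frac12\int k^2\,\Upsilon(\hat\nu/k^2)\dk$, where $\Upsilon(x)=\sqrt{1+2x}-1-x+\frac12x^2$. On $[-\frac12,\infty)$ the function $\Upsilon$ is strictly increasing, and
\begin{equation}\label{eq:Ups}
|\Upsilon(x)|\le C\min\{x^2,|x|^3\}.
\end{equation}

\begin{lemma}\label{lem:stab}
\begin{enumerate}
\item[(a)] If $\nu$ is $\kappa$-stable, then $(1-\kappa)k^2+2\hat\nu(k)\ge0$.
\item[(b)] Multiplying $\rho$ by $s^2$ replaces the profile $\nu$ by its image $\nu^s$ under $x\mapsto sx$. If $\nu$ is $\kappa$-stable and $1-\kappa'=s^2(1-\kappa)\le1$, then $\nu^s$ is $\kappa'$-stable.
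\item[(c)] The measure $\delta_0$ is strictly stable, and $(8\pi)^{5/2}I(\delta_0)=4\pi\cdot\frac{128}{15\sqrt\pi}$. On the stable measures $I$ is bounded and weakly continuous, and $\delta_0$ is its only maximizer.
\item[(d)] The measure $\sigma_r$ is stable if $r^2\le6$, and not stable if $r>2\pi$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) is the second variation at $\psi=1$, and (b) is scaling. For (c), use \eqref{eq:Ups}, the monotonicity of $\Upsilon$, and $\int_0^\infty k^4\Upsilon(k^{-2})\,dk=8\sqrt2/15$.

For (d), the identity $(s^2-1)(t^2-1)+(s-t)^2=(st-1)^2$ gives
\[
\cE_0(\psi)\ge\int\big(k^2-1+\hat\nu(k)\big)\big|\widehat{\psi-1}\big|^2\dk ,
\]
and $1-\hat\sigma_r(k)\le r^2k^2/6$. If $r>2\pi$, there is $\phi\in C_c^\infty(\{|x|<r/2\})$ with $\|\nabla\phi\|_2<\|\phi\|_2$. Let $\theta\in1+C_c^\infty$ vanish for $|x|\le2r$. Since $\la\phi^2,\sigma_r*\phi^2\ra=0$, we have $\cE_0(t\phi+\theta)=t^2(\|\nabla\phi\|_2^2-\|\phi\|_2^2)+\cE_0(\theta)$. This is negative for large $t$.
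\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:range}]
The bounds on $r_*$ are Lemma~\ref{lem:stab}(d). Let $r<r_*$. By Lemma~\ref{lem:stab}(b), all $\sigma_{r'}$ with $r'\le r$ are $\kappa$-stable with a common $\kappa>0$. Since $\cE_\kappa$ is affine in $\nu$, so is every radial probability measure on $\{|x|\le r\}$. These measures form a weakly compact set that contains $\nu_{v,\rho}$. Hence (i) follows from Theorem~\ref{thm:main} by passing to subsequences.

If $r>r_*$, approximate an unstable $\sigma_{r'}$ with $r'<r$ by a bounded radial probability density $W$ supported in $\{|x|\le r\}$. A good enough approximation is unstable too. For $v_j=W/j$ we have $\omega_j\to0$ uniformly, so $(v_j,1/(8\pi a_j))$ is dilute with profile $W$. This gives (ii).

Finally, since $a\le R$, every sequence with $\rho aR^2\to0$ is dilute with profile $\delta_0$. As $128/(15\sqrt\pi)>4$, part (iii) follows by contradiction.
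\end{proof}

\section{Reduction to bounded density}\label{sec:red}
\subsection{Two localization formulas}
Let $F_\alpha(X)=\sum_if_\alpha(x_i)$ for finitely many smooth functions $f_\alpha$, and let $b(t)=\cos(\pi t/2)1_{\{|t|\le1\}}$. For integers $\mathbf n=(n_\alpha)$ put $\Psi_{\mathbf n}=\Psi\prod_\alpha b(F_\alpha-n_\alpha)$. Then $\sum_{\mathbf n}\Psi_{\mathbf n}^2=\Psi^2$, and $|F_\alpha-n_\alpha|\le1$ on the support of $\Psi_{\mathbf n}$. The IMS formula reads
\begin{equation}\label{eq:IMS}
\sum_{\mathbf n}\la\Psi_{\mathbf n},H_N\Psi_{\mathbf n}\ra=\la\Psi,H_N\Psi\ra+\frac{\pi^2}4\,\E\sum_{i,\alpha}|\nabla f_\alpha(x_i)|^2 .
\end{equation}

Next let $\theta,\bar\theta$ be Lipschitz functions on $\R^3$ with $\theta^2+\bar\theta^2=1$. For each subset $J$ of the particles, multiply $\Psi$ by $\prod_{i\in J}\theta(x_i)\prod_{i\notin J}\bar\theta(x_i)$ and regard the variables outside $J$ as parameters. This gives a mixture of states with varying particle number, the \emph{$\theta$-localization} of $\Psi$. Its mean particle number is $\E\sum_i\theta(x_i)^2$, and its mean energy is
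\begin{equation}\label{eq:Fock}
\begin{split}
\sum_i\|\nabla_i\theta(x_i)\Psi\|^2+\E\sum_{i<j}&\theta(x_i)^2\theta(x_j)^2v(x_i-x_j)\\
&\le\la\Psi,H_N\Psi\ra+\E\sum_i\big(|\nabla\theta|^2+|\nabla\bar\theta|^2\big)(x_i).
\end{split}
\end{equation}

\subsection{Removing crowded cubes}
Tile $\R^3$ by cubes of side $\ell\le1$ with centers in $\ell\mathbb Z^3$. A configuration is \emph{$(M,\ell)$-admissible} if every cube contains at most $M\ell^3/\eps$ of its points. A state is admissible if it vanishes on all other configurations. We call $n$ \emph{$\mu$-optimal} if
\begin{equation}\label{eq:opt}
E(n-k,L)\ge E(n,L)-\mu k\qquad\text{for }0\le k\le n.
\end{equation}
Any minimizer of $E(n,L)-\mu n$ over a range $0\le n\le N$ has this property.

\begin{lemma}\label{lem:remove}
Let $0<\mu\le2$, $K\ge1$, $L\ge1$ and $s=\lceil\eps^{-1/2}\rceil$. Let $n$ be $\mu$-optimal, and suppose that the ground state $\Psi\ge0$ of $H_n$ satisfies
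\begin{equation}\label{eq:moment}
\sup_{z\in\R^3}\Big\|\sum_ie^{-|x_i-z|}\Big\|_{L^s(\Prob)}\le K/\eps .
\end{equation}
Put $M=CK$. If $\eps$ is small, depending only on $\ell$, there is an $(M,\ell)$-admissible state $\Psi'$ of $n'\le n$ particles with
\[
\la\Psi',H_{n'}\Psi'\ra-\mu n'\le E(n,L)-\mu n+C_*\eps(L^3+\eps n).
\]
\end{lemma}

\begin{proof}
Let $\rho^{(k)}$ be the $k$-particle density of $\Psi$, and let $\Delta^{(k)}$ be the Laplacian on $\R^{3k}$ in the first $k$ variables. Since $v\ge0$, the Feynman-Kac formula gives the pointwise bound
\[
\Psi\le e^{E(n,L)}\big(e^{\Delta^{(k)}}\otimes e^{-H_{n-k}}\big)\Psi .
\]
Take the $L^2$ norm in the last $n-k$ variables. Minkowski's inequality, \eqref{eq:opt} and Jensen's inequality yield $\rho^{(k)}\le e^{2\mu k}e^{\Delta^{(k)}}\rho^{(k)}$. The heat kernel on $\R^3$ is at most $Ce^{-|x|}$. So H\"older's inequality and \eqref{eq:moment} give $\rho^{(s)}\le(CK/\eps)^s$.

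Fix $\chi_1\in C_c^\infty(\R^3)$ with $0\le\chi_1\le1$ and $\chi_1=1$ on $[-\frac32,\frac32]^3$. For $\alpha\in\ell\mathbb Z^3$ let $f_\alpha=\eps\ell^{-3}\chi_1((\cdot-\alpha)/\ell)$, and let $N_\alpha$ count the particles in $\supp f_\alpha$. Only $CL^3\ell^{-3}$ of these supports meet $\Lambda$. The $s$-th factorial moment of $N_\alpha$ is at most $N_0^s$, where $N_0=C_1K\ell^3/\eps$ with $C_1$ universal. For small $\eps$ we have $s\le N_0$, and therefore
\begin{equation}\label{eq:tail}
\E\big[N_\alpha1_{\{N_\alpha\ge4N_0\}}\big]\le2^{1-s}N_0 .
\end{equation}

Apply \eqref{eq:IMS}, at a cost $C_*\eps^2n$. Given $\mathbf n$, call the cube with center $\alpha$ crowded if $n_\alpha>4C_1K+1$. On the support of $\Psi_{\mathbf n}$, crowded cubes have $N_\alpha\ge4N_0$. The other cubes contain at most $M\ell^3/\eps$ particles, with $M=4C_1K+2$.

Now localize $\Psi_{\mathbf n}$ with $\theta=\sin(\frac\pi2\min\{1,d/\ell\})$, where $d$ is the distance to the union of the crowded cubes. The result is a mixture of admissible states. By \eqref{eq:Fock}, the mean of $H-\mu N$ rises by at most $C\ell^{-2}$ for each particle with $d<\ell$. After summing over $\mathbf n$, \eqref{eq:tail} bounds this increase by $C_*2^{-s}L^3/\eps\le C_*\eps L^3$. Some state in the mixture does at least as well as the average.
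\end{proof}

\section{Energy at bounded density}\label{sec:high}
The following estimate is proved in this section and the next.

\begin{proposition}\label{prop:adm}
Let $\nu$ be strictly stable. There is a function $t(L)$, tending to $0$ as $L\to\infty$ and depending only on the sequence $(\nu_\eps)$, with the following property. Given $M\ge1$ and $\eta>0$, there are $\ell\le1$, $\beta\le0$ and $\mu_\eps=1+O(\eps)$ such that, for small $\eps$,
\begin{equation}\label{eq:mubeta}
\frac{\mu_\eps-1}{2\eps}+\beta\ge I(\nu)-\eta,
\end{equation}
and, for all $N$, all $L\ge1$ and all $(M,\ell)$-admissible states,
\begin{equation}\label{eq:adm}
\la\Psi,H_N\Psi\ra\ge\big(\mu_\eps+\eps\beta-t(L)\big)N-\frac{\mu_\eps}{2\eps}\big(L^3+CL^{5/2}\big).
\end{equation}
\end{proposition}

\subsection{Setup and notation}
Fix a radial $\chi\in C_c^\infty(\{|k|<1\})$ with $0\le\chi\le1$ and $\chi=1$ for $|k|\le\frac12$. Define operators on $L^2(\R^3)$ by
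\[
S=\chi(-i\ell\nabla),\qquad Q=1-S,\qquad P=p(-i\nabla),\quad\text{where }p(k)=\chi(\ell k/8).
\]
A subscript $i$ indicates action on $x_i$. Let $\phi$ be the convolution kernel of $P$, and let $\phi^*(x)=\ell^{-3}(1+|x|/\ell)^{-6}$. The kernels of $S$, $P$ and $P^2$ are bounded by $C\phi^*$. For an admissible configuration $Y$ and $0\le\gamma\in L^1$,
\begin{equation}\label{eq:sum}
\sum_{y\in Y}\phi^*(x-y)\le CM/\eps,\qquad\sum_{y\in Y}(\gamma*\phi^*)(x-y)\le CM\|\gamma\|_1/\eps .
\end{equation}

Most errors will be controlled by
\[
\cD=\sum_i\la\Psi,d(-i\nabla_i)\Psi\ra,\qquad d(k)=\min\{1,\ell^2k^2\}.
\]
We have
\begin{equation}\label{eq:d}
(1-\chi(\ell k))^2\le4d(k),\qquad1-p(k)^2\le d(k),\qquad|1-e^{ikh}|^2\le4(1+|h|/\ell)^2d(k).
\end{equation}
For a weight $\gamma$, possibly signed, we write $\|\Xi\|^2_{\gamma,ij}=\int\gamma(x_i-x_j)\Xi^2$. We drop $ij$ when it is clear.

\begin{lemma}\label{lem:filter}
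Let $T$ be one of $S$, $P$, $P^2$.
\begin{enumerate}
\item[(a)] Let $\gamma\ge0$ and $i\notin J$, and let $\Xi$ vanish unless $(x_j)_{j\in J}$ is admissible. Then
\[
\sum_{j\in J}\big(\|T_i\Xi\|^2_{\gamma,ij}+\|T_j\Xi\|^2_{\gamma,ij}\big)\le CM\eps^{-1}\|\gamma\|_1\|\Xi\|^2 .
\]
\item[(b)] For real $\psi\in L^2(\R^3)$ there is $e_\psi\ge0$ with
\[
|T(\psi^2)-(T\psi)^2|\le\phi^**e_\psi,\qquad\int e_\psi\le C\la\psi,d(-i\nabla)\psi\ra .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) follows from $(T\psi)^2\le C\phi^**\psi^2$ and \eqref{eq:sum}. The kernel $T(x)$ has integral $1$, so
\[
T(\psi^2)(x)-(T\psi)(x)^2=\tfrac12\iint T(x-y)T(x-y')(\psi(y)-\psi(y'))^2\,dy\,dy'.
\]
Rapid decay gives $|T(x-y)T(x-y')|\le C\phi^*(x-y)\phi^*(y-y')$. Take $e_\psi(y)=C\int\phi^*(h)(\psi(y)-\psi(y+h))^2dh$ and use \eqref{eq:d}.
\end{proof}

\subsection{Estimates on high momenta}
By \eqref{eq:scat}, $|P^2\omega|\le C\eps/\ell$. Define
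\begin{equation}\label{eq:nuprime}
\nu'=\nu_\eps\,(1+P^2\omega),\qquad\mu_\eps=\int\nu'=1+\eps\int\frac{p^2\hat\nu_\eps^2}{2k^2}\dk .
\end{equation}
For small $\eps$ we have $0\le\nu'\le2\nu_\eps$. Also $\hat\nu'\to\hat\nu$ locally uniformly.

\begin{lemma}\label{lem:high}
Let $M\le A\le\frac12\ell^{-2}$ and $\vartheta=1-A\ell^2$. For small $\eps$, every admissible state satisfies
\[
\la\Psi,H_N\Psi\ra\ge\vartheta\sum_i\|\nabla_iP_i\Psi\|^2+\frac\eps2\,\E\sum_{i\ne j}(P^2\nu')(x_i-x_j)+(A-CM)\cD-CAM\ell\eps N .
\]
\end{lemma}

\begin{proof}
\emph{Step 1: the potential energy.} Let $\Phi_{ij}=S_iS_j\Psi$, $g_{ij}=g(x_i-x_j)$ and $\Sigma_i=\sum_{j\ne i}g_{ij}\Phi_{ij}$. Expanding $v\,(\Psi-(1-\omega)\Phi_{ij})^2\ge0$ gives
\begin{equation}\label{eq:pot}
\begin{split}
\E\sum_{i<j}v(x_i-x_j)\ge{}&\sum_i\la(1-P_i^2)\Psi,\Sigma_i\ra\\
&+\frac12\sum_{i\ne j}\Big(\|P_i^2\Psi\|_g^2-\|P_i^2\Psi-\Phi_{ij}\|_g^2+\|\Phi_{ij}\|^2_{g\omega}\Big).
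\end{split}
\end{equation}
Since $PS=S$, we have $P_i^2\Psi-\Phi_{ij}=P_i^2Q_i\Psi+S_iQ_j\Psi$. Apply Lemma~\ref{lem:filter}(a) to $Q_i\Psi$, summing over $j$, and to $Q_j\Psi$, summing over $i$. Apply it also to $S_i\Psi$. This gives
\begin{equation}\label{eq:two}
\sum_{i\ne j}\|P_i^2\Psi-\Phi_{ij}\|_g^2\le CM\cD,\qquad\sum_{i\ne j}\|\Phi_{ij}\|_g^2\le CMN .
\end{equation}

\emph{Step 2: the kinetic energy.} Write $k^2=Ad+p^2\tau+(1-p^2)\tau$ with $\tau=k^2-Ad\ge\vartheta k^2$. On the support of $1-p^2$ we have $|k|\ge4/\ell$ and $\tau=k^2-A$. Completing a square, we obtain
\begin{equation}\label{eq:kin}
\sum_i\Big(\|\nabla_i\Psi\|^2+\la(1-P_i^2)\Psi,\Sigma_i\ra\Big)\ge A\cD+\sum_i\Big(\vartheta\|\nabla_iP_i\Psi\|^2-\frac14\la\Sigma_i,\Gamma_i\Sigma_i\ra\Big).
\end{equation}
Here $\Gamma$ is convolution with the function whose Fourier transform is $(1-p^2)/(k^2-A)$. For $\ell=1$ this symbol is bounded in $H^2$, uniformly in $A\le\frac12$. By scaling, $\|\Gamma\|_1\le C\ell^2$.

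\emph{Step 3: off-diagonal terms.} The function $g_{ij}\Phi_{ij}$ has Fourier support in $|k_i+k_j|\le2/\ell$. Where $|k_i|\ge4/\ell$, this forces $|k_j|\ge2/\ell$. Hence $\Gamma_ig_{ij}\Phi_{ij}=Q_j\Gamma_ig_{ij}\Phi_{ij}$. For distinct $i,j,l$ it follows that
\[
\la g_{ij}\Phi_{ij},\Gamma_ig_{il}\Phi_{il}\ra=\la g_{ij}Q_l\Phi_{ij},\Gamma_ig_{il}Q_j\Phi_{il}\ra .
\]
By Cauchy-Schwarz, the sum of these terms is at most
\[
\sum_{i,j,l\text{ distinct}}\int g(x_i-x_j)\,(|\Gamma|*g)(x_i-x_l)\,(S_jS_iQ_l\Psi)^2 .
\]
Use Lemma~\ref{lem:filter}(a) first for the sum over $j$ and then for the sum over $i$. The result is at most $CM^2\ell^2\cD\le CM\cD$.

\emph{Step 4: diagonal terms.} Split $\Gamma=\Gamma'+\Gamma''$ with $\Gamma'=G-P^2G$. Integrating the symbol of $\Gamma''$ gives $|\Gamma''|\le CA\ell$. By Cauchy-Schwarz and \eqref{eq:two},
\[
\sum_{i\ne j}\la g_{ij}\Phi_{ij},\Gamma_i''g_{ij}\Phi_{ij}\ra\le CA\ell\eps\sum_{i\ne j}\|\Phi_{ij}\|_g^2\le CAM\ell\eps N .
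\]
Let $\mathsf t_i^h$ translate $x_i$ by $h$. Since $\Gamma'*g=2(\omega-P^2\omega)$, we have the identity
\[
\la g_{ij}\Phi_{ij},\Gamma_i'g_{ij}\Phi_{ij}\ra=2\|\Phi_{ij}\|^2_{g(\omega-P^2\omega)}-\frac12\int\Gamma'(h)\,\|(1-\mathsf t_i^h)\Phi_{ij}\|^2_{g\,g(\cdot+h)}\,dh .
\]
We have $\Gamma'\ge-C/\ell$. Also $|h|^2|\Gamma'(h)|\le C\ell$, because the Laplacian of $(1-p^2)/k^2$ has $L^1$ norm $C\ell$. Thus $\Gamma'(h)\ge-C\ell^{-1}(1+|h|/\ell)^{-2}$. Now use Lemma~\ref{lem:filter}(a), \eqref{eq:d} and $\int\|g\,g(\cdot+h)\|_1dh=\eps^2$. They show that the last term, summed over $i\ne j$, is at most $CM\eps\ell^{-1}\cD$.

\emph{Step 5: conclusion.} When we add \eqref{eq:pot} and \eqref{eq:kin}, the terms with weight $g\omega$ cancel. Apart from the errors above, the remaining interaction is
\[
\frac12\sum_{i\ne j}\Big(\|P_i^2\Psi\|_g^2+\|\Phi_{ij}\|^2_{gP^2\omega}\Big).
\]
By \eqref{eq:two}, replacing $\Phi_{ij}$ by $P_i^2\Psi$ here costs at most $CM\cD+CM\eps^2\ell^{-2}N$. We are left with $\frac\eps2\sum_{i\ne j}\|P_i^2\Psi\|_{\nu'}^2$. Finally, by Lemma~\ref{lem:filter}(b) and \eqref{eq:sum}, replacing $(P_i^2\Psi)^2$ by $P_i^2(\Psi^2)$ costs at most $CM\cD$.
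\end{proof}

\section{Bogoliubov calculation}\label{sec:bog}
For an admissible state define
\[
m(x)=\eps\sum_i\phi(x-x_i),\qquad\xi=m-\E m,\qquad\varrho(x)=\eps N\int q(x,Y)^2\,dY,
\]
where $q=P_1\Psi$ and $Y=(x_2,\dots,x_N)$. By \eqref{eq:sum}, \eqref{eq:d} and Lemma~\ref{lem:filter}(b),
\begin{equation}\label{eq:rho}
\varrho+|\E m|\le CM,\qquad\|\E m-\varrho\|_1\le C\eps\cD,\qquad\eps(N-\cD)\le\int\varrho\le\eps N .
\end{equation}
We set $\delta=\eps^{1/4}$.

\begin{lemma}\label{lem:low}
Let $u$ be real and even with $\hat u\in C_c^\infty$. Suppose that $\|\xi\|_\infty\le C\delta$ on the support of $\Psi$. Then
\[
\begin{split}
\eps\sum_i\|\nabla_iP_i\Psi\|^2\ge{}&(1-\sqrt\delta)\|\nabla\sqrt\varrho\|_2^2-\E\int k^2(\hat u+\hat u^2)|\hat\xi|^2\dk\\
&+\eps^2N\int p^2k^2\hat u\dk-C_*\sqrt\delta\,\mathcal R ,
\end{split}
\]
where $\mathcal R=\E\|\xi\|_2^2+\|(\varrho-1)_+\|_2^2+\eps^2N+\eps\cD$.
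\end{lemma}

\begin{proof}
Write $[F](x)=\eps N\int q(x,Y)^2F(x,Y)\,dY$. If $F$ is symmetric in $Y$, Lemma~\ref{lem:filter}(b) gives
\begin{equation}\label{eq:transfer}
\Big\|[F]-\eps\,\E\sum_i\phi(\cdot-x_i)F(\cdot,X\setminus x_i)\Big\|_1\le C\eps\cD\sup|F|.
\end{equation}
The supremum runs over all $x$ and over those $Y$ for which $\Psi(\cdot,Y)\ne0$. Consider the vector field
\[
Z(\cdot,Y)=\nabla u*\Big(\eps\sum_{y\in Y}\phi(\cdot-y)-\E m\Big).
\]
Then $Z(x,X\setminus x_i)=\nabla u*\xi(x)-\eps\nabla u*\phi(x-x_i)$. In particular $|Z|+|\dv Z|\le C_*\delta$ for the relevant $Y$.

Let $B=\nabla\sqrt\varrho/\sqrt\varrho$, with $B=0$ where $\varrho=0$. Then $\eps N\int q\nabla_xq\,dY=\varrho B$. Expanding $\|\nabla_xq-(B-Z)q\|^2\ge0$ and integrating by parts gives
\begin{equation}\label{eq:field}
\eps N\|\nabla_xq\|^2\ge\|\nabla\sqrt\varrho\|_2^2+\int\big([\dv Z]-[Z^2]+2B\cdot[Z]\big).
\end{equation}
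We evaluate the three terms with \eqref{eq:transfer}. Since $\E\xi=0$,
\[
\int[\dv Z]\ge-\E\int k^2\hat u|\hat\xi|^2\dk+\eps^2N\int p^2k^2\hat u\dk-C_*\delta\eps\cD .
\]
Next, $m\le1+(\varrho-1)_++|\E m-\varrho|+C\delta$ and $|\nabla u*\xi|\le C_*\delta$. Therefore
\[
\int[Z^2]\le\E\int m|\nabla u*\xi|^2+C_*\delta(\eps^2N+\eps\cD)\le\E\int k^2\hat u^2|\hat\xi|^2\dk+C_*\delta\mathcal R .
\]
Finally, $\E[m\,\nabla u*\xi]=\E[\xi\,\nabla u*\xi]$, so $\|[Z]\|_1\le C_*\mathcal R$. As $|[Z]|\le C_*\delta\varrho$, we get
\[
2\int|B\cdot[Z]|\le\sqrt\delta\,\|\nabla\sqrt\varrho\|_2^2+\delta^{-1/2}\int\frac{|[Z]|^2}\varrho\le\sqrt\delta\,\|\nabla\sqrt\varrho\|_2^2+C_*\sqrt\delta\,\mathcal R .
\]
Inserting these bounds in \eqref{eq:field} proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:adm}]
Let $\nu$ be $\kappa$-stable with $\kappa>0$. Put $A=C_0M$ with a large universal $C_0$, and take $\ell$ so small that $A\ell^2\le\kappa/4$.

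\emph{Step 1: localizing the density.} Apply \eqref{eq:IMS} with $F_\alpha=m(\alpha)/\delta$ for $\alpha\in\frac\ell8\mathbb Z^3$. We omit the $\alpha$ for which $|m(\alpha)|\le\delta$ for all $X\in\Lambda^N$, which leaves finitely many. The cost is $C_*\eps^{3/2}N$.

A Schwartz function with Fourier support in $|k|\le8/\ell$ is recovered from its values on $\frac\ell8\mathbb Z^3$ by a rapidly decaying sampling kernel. Its supremum is therefore at most $C$ times the supremum of these values. So for two configurations in the support of $\Psi_{\mathbf n}$, the functions $m$ differ by at most $C\delta$. We may thus assume $\|\xi\|_\infty\le C\delta$.

\emph{Step 2: the fluctuations.} By Lemma~\ref{lem:stab}(a), $\vartheta k^2+2\hat\nu>0$ everywhere. Set
\[
y(k)=\tfrac12\Big(\sqrt{1+2\hat\nu(k)/(\vartheta k^2)}-1\Big)>-\tfrac12 .
\]
This function is continuous for $k\ne0$ and tends to $+\infty$ at $0$. Choose $u$ with $-\frac12\le\hat u<y$ on $\supp p$ and $\int p^2k^2(y-\hat u)\dk\le\ell$. Then
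\begin{equation}\label{eq:margin}
\tfrac12\hat\nu-\vartheta k^2(\hat u+\hat u^2)\ge c_*\qquad\text{on }\supp p .
\end{equation}
In particular $\beta_0:=\int p^2(\vartheta k^2\hat u-\frac12\hat\nu)\dk\le0$.

The interaction in Lemma~\ref{lem:high}, multiplied by $\eps$, equals
\[
\tfrac12\la\E m,\nu'*\E m\ra+\tfrac12\E\la\xi,\nu'*\xi\ra-\tfrac12\eps^2N\int p^2\hat\nu'\dk .
\]
By \eqref{eq:rho}, replacing $\E m$ by $\varrho$ costs at most $CM\eps\cD$. Now insert Lemma~\ref{lem:low}. Since $\hat\xi$ is supported in $\supp p$, \eqref{eq:margin} shows that the terms containing $\xi$ have a non-negative sum for small $\eps$. Put $\beta=\beta_0-C_2AM\ell$, where the universal constant $C_2$ is large enough to absorb the $o(1)$ terms and the cost of Step 1. For $C_0$ large and $\eps$ small we obtain
\begin{equation}\label{eq:GP}
\begin{split}
\eps\la\Psi,H_N\Psi\ra\ge{}&(1-\tfrac\kappa2)\|\nabla\sqrt\varrho\|_2^2+\tfrac12\la\varrho,\nu'*\varrho\ra-C_*\sqrt\delta\,\|(\varrho-1)_+\|_2^2\\
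&+2\eps\cD+\eps^2\beta N .
\end{split}
\end{equation}

By \eqref{eq:nuprime} and the choice of $u$,
\[
\lim_{\eps\to0}\frac{\mu_\eps-1}{2\eps}+\beta\ge\frac12\int p^2\,\vartheta k^2\,\Upsilon\Big(\frac{\hat\nu}{\vartheta k^2}\Big)\dk-CAM\ell .
\]
Here we used $(\vartheta^{-1}-1)\int p^2k^{-2}\dk\le CA\ell$. By \eqref{eq:Ups}, the right side tends to $I(\nu)$ as $\ell\to0$. So \eqref{eq:mubeta} holds for small $\ell$.

\emph{Step 3: the mean density.} Let $0\le\theta\le1$ be $1$-Lipschitz, equal to $0$ within distance $2\sqrt L$ of $\Lambda$, and equal to $1$ beyond distance $2\sqrt L+1$. Put
\[
\psi=\sqrt{\varrho+\theta^2},\qquad\zeta=1-\theta^2,\qquad w=\psi^2-1=\varrho-\zeta .
\]
Then $\psi^2\le CM$ and $\psi-1\in H^1$, so $\cE_\kappa(\psi)\ge0$ by approximation. Also $\|\nabla w\|_2^2\le CM\|\nabla\psi\|_2^2$. Subtracting $(1-s)\cE_\kappa(\psi)$ for $0<s<1$, we find
\[
(1-\tfrac\kappa2)\|\nabla\psi\|_2^2+\tfrac12\la w,\nu'*w\ra\ge\int\Big(\frac{\kappa k^2}{CM}+\frac s2\hat\nu+\frac12(\hat\nu'-\hat\nu)\Big)|\hat w|^2\dk .
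\]
Recall that $\hat\nu(0)=1$, and that $\hat\nu'\to\hat\nu$ boundedly and locally uniformly. If first $s$ and then $\eps$ are small, the right side is at least $c_*\|w\|_2^2$. This absorbs the negative term in the first line of \eqref{eq:GP}, since $(\varrho-1)_+\le|w|$.

It remains to pass from $\psi$ back to $\varrho$. We have $\|\nabla\psi\|_2^2\le\|\nabla\sqrt\varrho\|_2^2+CL^2$ and
\[
\tfrac12\la\varrho,\nu'*\varrho\ra=\tfrac12\la w,\nu'*w\ra+\la\varrho,\nu'*\zeta\ra-\tfrac12\la\zeta,\nu'*\zeta\ra .
\]
Clearly $\la\zeta,\nu'*\zeta\ra\le\mu_\eps(L^3+CL^{5/2})$. Within distance $\sqrt L$ of $\Lambda$ we have $\nu'*\zeta\ge\mu_\eps-2\int_{|x|>\sqrt L}\nu_\eps$. The mass of $\varrho$ outside that region is at most $C\eps NL^{-3/2}$, because $\varrho\le C\eps\E\sum_i\phi^*(\cdot-x_i)$. With \eqref{eq:rho} we get
\[
\la\varrho,\nu'*\zeta\ra\ge\eps(\mu_\eps-t(L))N-2\eps\cD,\qquad t(L):=2\sup_\eps\int_{|x|>\sqrt L}\nu_\eps+CL^{-3/2}.
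\]
The sequence $(\nu_\eps)$ is tight, so $t(L)\to0$. Inserting these estimates in \eqref{eq:GP} gives \eqref{eq:adm}.
\end{proof}

\section{Estimating the energy from below}\label{sec:lower}
In this section $\nu$ is strictly stable. We must verify \eqref{eq:moment} with $K$ independent of $L$. The first step is to show that a high density costs more than the chemical potential.

\begin{lemma}\label{lem:dense}
There are $c\in(0,\frac12)$ and $D_0\ge1$ with the following property. If $D\ge D_0$, $K\ge1$ and $\eps$ is small, depending on $D$ and $K$, then
\[
E(k,D)\ge(1+c)k-CD^3/\eps\qquad\text{for all }k\le K/\eps .
\]
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:stab}(b), for small $c$ the profile at density $(1+3c)/\eps$ is still strictly stable. Apply Proposition~\ref{prop:adm} at that density and return to our units. We find $D_0$ such that for every $M$ there is an $\ell$ for which
\[
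\la\Psi',H_{n'}\Psi'\ra\ge(1+c)n'-CD^3/\eps
\]
holds for small $\eps$ and all $(M,\ell)$-admissible states in a cube of side $D\ge D_0$. Here $D_0$ does not depend on $M$, because the function $t$ does not.

Let $n$ minimize $E(n,D)-(1+c)n$ over $n\le K/\eps$. Then \eqref{eq:moment} holds trivially. Lemma~\ref{lem:remove} with $\mu=1+c$ gives the claim.
\end{proof}

\begin{lemma}\label{lem:moment}
There is $K$ such that, for small $\eps$, the bound \eqref{eq:moment} holds for all $L$, all $\mu\le1+c/4$ and all $\mu$-optimal $n$.
\end{lemma}

\begin{proof}
Let $\gamma=\sqrt c/2$ and $k=\lfloor K'/\eps\rfloor$, with $K'$ to be chosen. Put $W_z=\sum_ie^{-2\gamma|x_i-z|}$. Since $2\gamma\le1$ and $k\ge s$, it suffices to prove that $\mathcal M:=\sup_z\|W_z\|_{L^k(\Prob)}\le2k$. We may assume $n\ge k$.

Let $\Theta=\prod_{i\le k}e^{-\gamma|x_i-z|}$. The eigenvalue equation gives
\[
\la\Theta\Psi,(H_n-E(n,L))\Theta\Psi\ra=k\gamma^2\,\E\Theta^2 .
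\]
Let $H_k$ act on the first $k$ variables. Since $H_n\ge H_k+E(n-k,L)$, \eqref{eq:opt} yields
\[
\la\Theta\Psi,H_k\Theta\Psi\ra\le k(1+c/2)\,\E\Theta^2 .
\]

Localize these $k$ variables to the cube of side $D\ge D_0$ centered at $z$. We take $\theta=1$ for $|x-z|\le D/4$, and $|\nabla\theta|+|\nabla\bar\theta|\le C/D$. Let $\Prob'$ be the probability measure proportional to $\Theta^2\Psi^2$. By \eqref{eq:Fock} and Lemma~\ref{lem:dense},
\[
(1+c)\,\Prob'(|x_1-z|\le D/4)\le1+c/2+CD^{-2}+CD^3/K' .
\]
If $D$ is large and then $K'$ is large, it follows that $\Prob'(|x_1-z|>D/4)\ge c/8$. Jensen's inequality gives
\[
\E\Theta/\E\Theta^2=\E'\Theta^{-1}\ge e^{k\gamma cD/32}.
\]

Now multiply by $n!/(n-k)!$, which turns the expectations into sums over $k$-tuples of distinct particles. Each weight is at most $1$, so the sum for $\Theta^2$ is at least $(W_z-k)_+^k$. The sum for $\Theta$ is at most the $k$-th power of
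\[
\sum_ie^{-\gamma|x_i-z|}\le C\int e^{-\gamma|z-z'|}W_{z'}\,dz' .
\]
Hence $\mathcal M\le k+C\gamma^{-3}e^{-\gamma cD/32}\mathcal M$. We choose $D$ so large that the last coefficient is at most $\frac12$. As $\mathcal M\le n<\infty$, the claim follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Take $K$ from Lemma~\ref{lem:moment} and $M=CK$ from Lemma~\ref{lem:remove}. Given $\eta>0$, take $\ell$, $\beta$ and $\mu_\eps$ from Proposition~\ref{prop:adm}. Let $N=\lfloor L^3/\eps\rfloor$, and let $n$ minimize $E(n,L)-\mu_\eps n$ over $n\le N$. Since $\beta\le0$, these three results give
\[
E(N,L)-\mu_\eps N\ge(\eps\beta-t(L))N-\frac{\mu_\eps}{2\eps}(L^3+CL^{5/2})-C_*\eps L^3 .
\]
Divide by $L^3$ and let $L\to\infty$. By \eqref{eq:mubeta}, the lower limit of $L^{-3}E(N,L)$ is at least $\frac1{2\eps}+I(\nu)-\eta-C_*\eps$. Since $\eta$ was arbitrary, the theorem follows.
\end{proof}

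\section{Estimating the energy from above}\label{sec:upper}
In this section $C$ may depend on all parameters that are fixed before $\eps\to0$.

\subsection{Gibbs measures as trial states}
Let $\T$ be a torus whose side exceeds ten times the sum of $L$ and the ranges of all kernels used below. Kernels are periodized, and $\Lambda$ is regarded as a subset of $\T$. Let $\mathcal W>0$ be a $C^1$ function on the finite configurations in $\T$, and assume that
\[
\lambda(x)=\lambda(x,X):=\mathcal W(X+x)/\mathcal W(X)
\]
is bounded. Now $\E$ refers to the probability measure proportional to $\mathcal W(X)\,dX/n!$ on $\bigcup_n\T^n$. We write $D_xF(X)=F(X+x)-F(X)$. Relabeling the points gives the Georgii-Nguyen-Zessin identity \cite{NZ},
\begin{equation}\label{eq:GNZ}
\E\sum_{x\in X}F(x,X-x)=\int_\T\E\big[\lambda(x,X)F(x,X)\big]dx .
\end{equation}
Thus the Fock space vector proportional to $\sqrt{\mathcal W}$ has particle density $\E\lambda(x)$ and energy density
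\[
\fe(x)=\E\Big[|\nabla\sqrt{\lambda(x)}|^2+\tfrac12\lambda(x)\sum_{y\in X}v(x-y)\Big].
\]
Our measures will satisfy the Poincar\'e inequality
\begin{equation}\label{eq:P}
\Var F\le C\eps^{-1}\,\E\int_\T|D_xF|^2dx .
\end{equation}

\begin{lemma}\label{lem:transfer}
Suppose that \eqref{eq:P} holds, that $\lambda,\fe\le C/\eps$, and that $\int_\Lambda\E\lambda\ge L^3/\eps$. For $N$ and $L$ as in Theorem~\ref{thm:upper},
\[
L^{-3}E(N,L)\le L^{-3}\int_\Lambda\fe+o(1).
\]
\end{lemma}

\begin{proof}
Localize to $\Lambda$ with a function $\theta$ that has bounded gradient and equals $1$ on the concentric cube $\Lambda'$ of side $L-2$. By the left side of \eqref{eq:Fock}, the resulting mixture has energy at most $\int_\Lambda\fe+CL^2/\eps$.

All particles in $\Lambda'$ are kept. Their number has mean at least $N+\frac12\eps L^3$, and by \eqref{eq:P} its variance is at most $CL^3/\eps$. So the mixture has at least $N$ particles with probability $1-O(\eps^{20})$. Since $E(n,L)$ is non-negative and non-decreasing in $n$, the lemma follows.
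\end{proof}

\subsection{The pair factor}
Let $\varphi=\ell^{-3}\varphi_1(\cdot/\ell)$, where $\varphi_1$ is a fixed smooth radial probability density of compact support. Put $\cK=G-\varphi*G$. By Newton's theorem, $\cK\ge0$ has compact support. It belongs to $L^{5/2}$, and to $W^{1,s}$ for $1\le s<\frac32$. The norms $\|\cK\|_1$ and $\|\nabla\cK\|_1$ are fixed multiples of $\ell^2$ and $\ell$. Define
\[
f_0=\frac{1-\omega}{1-\varphi*\omega}=1-\frac{\eps\,\cK*\nu_\eps}{2(1-\varphi*\omega)} .
\]
Since $\|\varphi*\omega\|_{C^1}\le C\eps$, for small $\eps$ we have
\begin{equation}\label{eq:f0}
0<f_0\le1,\qquad1-f_0^2\le2\eps\,\cK*\nu_\eps,\qquad\|\nabla f_0\|_1\le\eps\big(\|\nabla\cK\|_1+o(1)\big).
\end{equation}
For a fixed real even $h_1\in C_c^\infty$, set
\[
f=f_0e^{-\eps h_1/2},\qquad h_\eps=(1-f^2)/\eps,\qquad h=\cK*\nu+h_1,\qquad\fe_2=|\nabla f|^2+\tfrac12vf^2 .
\]

\begin{lemma}\label{lem:pair}
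We have $h_\eps\to h$ in $W^{1,1}\cap W^{1,4/3}\cap L^2$. Moreover $\fe_2/\eps\to\nu/2$ weakly, and
\[
\int\fe_2\le\frac\eps2+\eps^2\int\frac{(k^2\hat h-\hat\nu)^2}{4k^2}\dk+o(\eps^2).
\]
\end{lemma}

\begin{proof}
Translations are continuous in $L^s$, so $F*\nu_\eps\to F*\nu$ in $L^s$ for every $F\in L^s$ with $1\le s<\infty$. Hence $2(1-f_0)/\eps\to\cK*\nu$ in $W^{1,s}$ for $s<\frac32$. Also $1-f_0\to0$ in every $L^q$ with $q<\infty$. H\"older's inequality gives $(1-f_0)^2/\eps\to0$ in the same spaces $W^{1,s}$. With Sobolev's inequality, this proves the first claim.

Write $f=(1-\omega)\Theta$. By the scattering equation,
\[
\fe_2=(1-\omega)^2|\nabla\Theta|^2-\dv\big(\Theta^2(1-\omega)\nabla\omega\big).
\]
The last term has integral $4\pi a=\eps/2$. Further, $\nabla\Theta/\eps\to\frac12\nabla(\varphi*G*\nu-h_1)$ in $L^2$, and $\varphi*G*\nu-h_1$ has Fourier transform $\hat\nu/k^2-\hat h$. This gives the bound on $\int\fe_2$.

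Finally, $\Theta^2(1-\omega)\to1$ in $L^4_{\rm loc}$, while $\nabla\omega/\eps$ is bounded in $L^{4/3}_{\rm loc}$. Hence $\fe_2/\eps+\Delta\omega/\eps\to0$ as distributions. So $\fe_2/\eps\to\nu/2$ vaguely, and the masses converge too.
\end{proof}

If $\inf\hat h>-1$, define
\[
\mathcal I(h)=\int\frac{(k^2\hat h-\hat\nu)^2+\hat\nu^2\hat h}{4k^2(1+\hat h)}\dk .
\]

\begin{lemma}\label{lem:h}
Let $\nu$ be stable and $\eta>0$. There are $c\in(0,\frac12)$, $\ell>0$ and real even $w_\pm\in C_c^\infty$ such that, with $h_1=w_+*w_+-w_-*w_-$,
\[
\|\cK\|_1\le c/20,\qquad\hat w_-^2\le1-2c,\qquad\mathcal I(h)\le I(\nu)+\eta .
\]
In particular $1+\hat h\ge c$.
\end{lemma}

\begin{proof}
The integrand of $\mathcal I$ is convex in $1/(1+\hat h)$. Its infimum is $\frac12k^2\Upsilon(\hat\nu/k^2)$, approached at $\hat h=\sqrt{1+2\hat\nu/k^2}-1$. Truncate this function to $[-1+5c,1/c]$, and interpolate to $\hat\nu/k^2$ for very large $|k|$. For small $c$, dominated convergence gives a continuous even function $\hat h'\ge-1+5c$ with $\mathcal I(h')\le I(\nu)+\eta/2$.

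Choose $\ell$ with $\|\cK\|_1\le c/20$. The function $\hat h'-\hat\cK\hat\nu$ is continuous, and it equals $\hat\varphi\hat\nu/k^2$ for large $|k|$. Approximate it in the norm $\sup(1+k^2)^2|\cdot|$ by an even $F\in C_c^\infty$ with $F\ge-1+4c$. The functional $\mathcal I$ is continuous under such approximations.

Let $\chi_2\in C_c^\infty$ be even, with values in $[0,1]$, and equal to $1$ on $\supp F$. Put $\hat w_-=\chi_2\sqrt{1-3c}$ and $\hat w_+=\chi_2\sqrt{1-3c+F}$. Then $\hat w_+^2-\hat w_-^2=F$. Finally approximate $w_\pm$ in the Schwartz topology by even functions in $C_c^\infty$.
\end{proof}

\subsection{The stable case}
\begin{proof}[Proof of Theorem~\ref{thm:upper} for stable $\nu$]
Fix the data of Lemma~\ref{lem:h}.

\emph{Step 1: the measure.} Fix $\delta>0$ with $2\delta(\|w_+\|_1+\|w_-\|_1)\le c/10$. Let $U$ be smooth, with $U(t)=t^2/2$ for $|t|\le\delta$. We require $|U'|\le2\delta$ and $0\le U''\le1$, and that $U''$ has compact support. Define
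\[
\xi_\pm=w_\pm*\Big(\eps\sum_{x\in X}\delta_x-1\Big),\qquad\cU=\frac1\eps\int_\T\big(U(\xi_+)-U(\xi_-)\big),
\]
\[
\mathcal W(X)=(z/\eps)^n\,e^{-\cU(X)}\prod_{i<j}f_0(x_i-x_j)^2 .
\]
The measure is translation invariant. We have $|D_x\cU|\le c/10$, so \eqref{eq:f0} and \eqref{eq:GNZ} give
\[
\eps\lambda\le ze^{c/10},\qquad\eps\,\E\lambda\ge ze^{-c/10}\big(1-2\|\cK\|_1ze^{c/10}\big).
\]
The last expression exceeds $1$ at $z=1+c/2$. By continuity we can choose $z\le1+c/2$ with $\E\lambda=1/\eps$. Then $\eps\lambda\le1+c$.

\emph{Step 2: the Poincar\'e inequality.} Write $D_xD_y\cU=\eps\cH(x,y)$. Then
\[
\cH(x,y)=\sum_\pm\pm\int w_\pm(t-x)\,w_\pm(t-y)\,\overline{U''_\pm}(t)\,dt ,
\]
where $\overline{U''_\pm}(t)$ is an average of $U''$ over points within $C\eps$ of $\xi_\pm(t)$. So $\cH$ is bounded and has finite range $R_0$, uniformly in $\eps$ and $X$. Replacing $\overline{U''_\pm}$ by $U''(\xi_\pm)$ changes $\cH$ by $O(\eps)$. After this replacement the $+$ term is a positive operator, and the $-$ term is at least $-(1-2c)$. We have
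\begin{equation}\label{eq:hX}
\lambda(y,X+x)=\lambda(y,X)\big(1-\eps h_X(x,y)\big),\qquad1-\eps h_X(x,y)=f_0(x-y)^2e^{-\eps\cH(x,y)} .
\end{equation}
By \eqref{eq:f0} and Schur's test, $h_X\ge-(1-2c)-2\|\cK\|_1-o(1)$ as an operator. Since $\eps\lambda\le1+c$, Theorem~\ref{thm:P} gives \eqref{eq:P}.

\emph{Step 3: moments.} We have $\E\xi_\pm=0$ and $|D_y\xi_\pm(x)|\le\eps|w_\pm(x-y)|$. For integers $s\ge1$, \eqref{eq:P} gives
\[
\Var(\xi_\pm^s)\le C_s\eps\,\E(|\xi_\pm|+\eps)^{2s-2}.
\]
By induction, $\E\xi_\pm^{2s}\le C_s\eps^s$. Hence $\Prob(|\xi_\pm(t)|>\delta/2)=O(\eps^\infty)$, meaning $O(\eps^s)$ for all $s$. So $U$ may be replaced by $t^2/2$ in the formulas for $\cH$ and $\nabla_xD_x\cU$. This gives, in $L^2(\Prob)$ and uniformly in $x$ and $y$,
\begin{equation}\label{eq:quad}
\cH(x,y)=h_1(x-y)+O(\eps^\infty),\qquad\nabla\log\sqrt{\lambda(x)}=\sum_{y\in X}\frac{\nabla f}f(x-y)+O(\eps^\infty).
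\end{equation}
The first estimate remains true if a point is added to $X$.

The field $\zeta(x)=\eps\lambda(x)-1$ is bounded and centered. By \eqref{eq:hX},
\[
D_y\zeta(x)=-\eps(1+\zeta(x))h_X(x,y).
\]
We have $|h_X(x,y)|\le\bar h(x-y)$, where $\bar h=(1-f_0^2)/\eps+C1_{\{|x|\le R_0\}}$. This function satisfies $\eps\bar h\le C$ and $\|\bar h\|_1+\|\bar h\|_{5/2}\le C$. Applying \eqref{eq:P} to $\zeta(x)$ and to $\zeta(x)^2$ gives
\begin{equation}\label{eq:zeta}
\E\zeta^2\le C\eps,\qquad\E\zeta^4\le C\eps^2+C\eps^3\int\bar h^4\le C\eps^{3/2},\qquad\E|\zeta|^3\le C\eps^{5/4}.
\end{equation}
The third bound follows from the first two by Cauchy-Schwarz.

\emph{Step 4: the covariance.} Let $\gamma_\eps(x)=\eps^{-1}\E\zeta(0)\zeta(x)$, which is bounded by \eqref{eq:zeta}. Consider $F=\zeta(x)+\eps\sum_{y\in X}h_\eps(x-y)$. Then
\[
D_yF=-\eps\zeta(x)h_X(x,y)+\eps\big(h_\eps(x-y)-h_X(x,y)\big).
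\]
So $\Var F\le C\eps^2$ by \eqref{eq:P}, \eqref{eq:quad} and \eqref{eq:zeta}. It follows that $\E\zeta(0)F=O(\eps^{3/2})$. On the other hand, \eqref{eq:GNZ} gives
\[
\begin{split}
\eps\,\E\Big[\zeta(0)\sum_{y\in X}h_\eps(x-y)\Big]&=\int h_\eps(x-y)\,\E\big[(1+\zeta(y))(\zeta(0)+D_y\zeta(0))\big]dy\\
&=\eps\,h_\eps*(\gamma_\eps-h_\eps)(x)+O(\eps^2).
\end{split}
\]
Therefore $\gamma_\eps+h_\eps*\gamma_\eps=h_\eps*h_\eps+o(1)$, uniformly on $\T$.

Regard this as an equation for bounded periodic functions on $\R^3$. By Lemma~\ref{lem:pair}, $\gamma_\eps+h*\gamma_\eps\to h*h$ boundedly and locally uniformly. Since $h\in L^1$ and $1+\hat h\ge c$, Wiener's lemma shows that $\delta_0+h$ has a convolution inverse in $\delta_0+L^1$. Hence $\gamma_\eps\to\gamma_0$ boundedly and locally uniformly, where
\[
\hat\gamma_0=\hat h^2/(1+\hat h).
\]

\emph{Step 5: the energy.} Insert the main term of the second formula in \eqref{eq:quad} into $\fe(0)$. Expand the square and apply \eqref{eq:GNZ} once or twice. The factors $\lambda$ that arise are evaluated by \eqref{eq:hX}, \eqref{eq:quad} and \eqref{eq:zeta}. Since $f\nabla f=-\frac\eps2\nabla h_\eps$, the result is $T_2+T_3$, where
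\[
T_2=\eps^{-2}\int\fe_2(y)\big(1+\eps\gamma_\eps(y)+O(\eps^2)\big)dy,
\]
\[
\begin{split}
T_3=\frac1{4\eps}\iint&\nabla h_\eps(y)\cdot\nabla h_\eps(y')\,\big(1-\eps h_\eps(y-y')\big)\\
&\times\Big(1+\eps\big(\gamma_\eps(y)+\gamma_\eps(y')+\gamma_\eps(y-y')\big)+O(\eps^{5/4})\Big)dy\,dy' .
\end{split}
\]
By Lemma~\ref{lem:pair} and Step 4,
\[
T_2\le\frac1{2\eps}+\int\Big(\frac{(k^2\hat h-\hat\nu)^2}{4k^2}+\frac{\hat\nu\hat h^2}{2(1+\hat h)}\Big)\dk+o(1).
\]
In $T_3$ the terms $1$, $\gamma_\eps(y)$ and $\gamma_\eps(y')$ on their own contribute nothing, because $\int\nabla h_\eps=0$. The terms containing $h_\eps(y-y')$ are controlled by Young's inequality with exponents $\frac43,\frac43,2$. Hence
\[
T_3\to\frac14\int k^2\hat h^2(\hat\gamma_0-\hat h)\dk=-\int\frac{k^2\hat h^3}{4(1+\hat h)}\dk .
\]
As $T_2+T_3=O(1/\eps)$, Cauchy-Schwarz shows that the remainder in \eqref{eq:quad} changes $\fe$ by $o(1)$. The three integrands above add up to that of $\mathcal I(h)$. Thus
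\[
\fe\le\frac1{2\eps}+\mathcal I(h)+o(1)\le\frac1{2\eps}+I(\nu)+\eta+o(1).
\]
Lemma~\ref{lem:transfer} completes the proof.
\end{proof}

\subsection{The unstable case}
\begin{proof}[Proof of Theorem~\ref{thm:upper} for unstable $\nu$]
Suppose $\cE_0(\psi_0)<0$. Repeat $\psi_0-1$ with a large period $D$ in each direction. Multiply the resulting periodic function by $1+O(D^{-3})$, so that its square has mean $1$, and call it $\psi$. As $D\to\infty$, the integral of $|\nabla\psi|^2+\frac12\psi^2(\nu*\psi^2)-\frac12$ over a cell tends to $\cE_0(\psi_0)$. Fix a large $D$ and add a small positive constant to $\psi^2$. We obtain a smooth periodic $\psi>0$ with
\begin{equation}\label{eq:mean}
\operatorname{mean}(\psi^2)>1,\qquad\operatorname{mean}\big(|\nabla\psi|^2+\tfrac12\psi^2(\nu*\psi^2)\big)<\tfrac12 .
\end{equation}

Let the side of $\T$ be a multiple of $D$. Take $h_1=0$ and
\[
\mathcal W(X)=\prod_i\frac{\psi(x_i)^2}\eps\prod_{i<j}f_0(x_i-x_j)^2 .
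\]
Then $\eps\lambda\le\psi^2$. For small $\ell$, \eqref{eq:f0} and Theorem~\ref{thm:P} give \eqref{eq:P}. Use \eqref{eq:GNZ}, \eqref{eq:f0} and $f_0\le1$. With $C$ independent of $\ell$, we get
\[
\eps\,\E\lambda\ge\psi^2-C\ell^2,\qquad\eps\,\fe\le|\nabla\psi|^2+\eps^{-1}\psi^2(\fe_2*\psi^2)+C\ell+o(1).
\]
In the second bound, the mixed term and the three-body term were estimated by $C\|\nabla f_0\|_1/\eps$ and by its square. By Lemma~\ref{lem:pair}, $\eps^{-1}\fe_2*\psi^2\to\frac12\nu*\psi^2$ uniformly. For small $\ell$ the claim now follows from \eqref{eq:mean} and Lemma~\ref{lem:transfer}.
\end{proof}

\appendix
\section{A Poincar\'e inequality}
We use the notation of Section~\ref{sec:upper}. The argument is that of \cite{KL,BCDP,KKO}. We include it because our interaction is not a pair interaction.

\begin{theorem}\label{thm:P}
Suppose that $0<\lambda\le\bar\lambda$ and $\lambda(y,X+x)=\lambda(y,X)(1-T_X(x,y))$. Suppose that for some $c\in(0,1)$ and all $X$ we have $T_X\ge-(1-c)/\bar\lambda$ as an operator on $L^2(\T)$. If $F$ is bounded by a polynomial in the particle number, then
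\[
\Var F\le c^{-1}\,\E\int\lambda(x)|D_xF|^2dx .
\]
\end{theorem}

\begin{proof}
First restrict the measure to at most $n_0$ particles. Then $\lambda=0$ on configurations with $n_0$ points. On those with $n_0-1$ points $T_X$ is the constant kernel $1$, which is a positive operator. So the hypothesis on $T_X$ persists.

By \eqref{eq:GNZ}, the form $\E\int\lambda|D_xF|^2$ belongs to the bounded self-adjoint operator
\[
\mathcal LF(X)=\sum_{y\in X}D_yF(X-y)-\int\lambda(y,X)D_yF(X)\,dy .
\]
Its kernel consists of the constants. A direct calculation gives
\[
\begin{split}
D_x\mathcal LF={}&D_xF+\sum_{y\in X}D_xD_yF(X-y)\\
&+\int\Big(\lambda(y,X)D_yF-\lambda(y,X+x)(D_yF+D_xD_yF)\Big)dy .
\end{split}
\]
Insert this in $\E(\mathcal LF)^2=\E\int\lambda\,D_xF\,D_x\mathcal LF$, and apply \eqref{eq:GNZ} to the sum. The terms containing $D_xF\,D_xD_yF$ cancel, and we obtain
\[
\begin{split}
\E(\mathcal LF)^2={}&\E\int\lambda|D_xF|^2+\E\iint\lambda(x,X)\lambda(y,X+x)|D_xD_yF|^2\\
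&+\E\iint T_X(x,y)\,\lambda(x)D_xF\,\lambda(y)D_yF .
\end{split}
\]
The second term is non-negative, and the third is at least $-(1-c)$ times the first. Hence $\mathcal L^2\ge c\mathcal L$, so $\mathcal L\ge c$ on the orthogonal complement of the constants. Finally let $n_0\to\infty$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{BBCOS1} G.~Basti, M.~Brooks, S.~Cenatiempo, A.~Olgiati and B.~Schlein, \emph{The Lee-Huang-Yang energy for a dilute gas of hard spheres: an upper bound}, arXiv:2603.13084.
\bibitem{BBCOS2} G.~Basti, M.~Brooks, S.~Cenatiempo, A.~Olgiati and B.~Schlein, \emph{Lee-Huang-Yang energy for dilute Bose gases: an upper bound for general potentials}, arXiv:2609.25314.
\bibitem{BCGOPS} G.~Basti, S.~Cenatiempo, A.~Giuliani, A.~Olgiati, G.~Pasqualetti and B.~Schlein, \emph{Upper bound for the ground state energy of a dilute Bose gas of hard spheres}, Arch. Ration. Mech. Anal. 248 (2024).
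\bibitem{BCS} G.~Basti, S.~Cenatiempo and B.~Schlein, \emph{A new second-order upper bound for the ground state energy of dilute Bose gases}, Forum Math. Sigma 9 (2021).
\bibitem{Bog} N.~N.~Bogoliubov, \emph{On the theory of superfluidity}, J. Phys. (USSR) 11 (1947).
\bibitem{BCDP} A.-S.~Boudou, P.~Caputo, P.~Dai Pra and G.~Posta, \emph{Spectral gap estimates for interacting particle systems via a Bochner-type identity}, J. Funct. Anal. 232 (2006).
\bibitem{BFS} B.~Brietzke, S.~Fournais and J.~P.~Solovej, \emph{A simple 2nd order lower bound to the energy of dilute Bose gases}, Comm. Math. Phys. 376 (2020); arXiv:1901.00539.
\bibitem{BS} B.~Brietzke and J.~P.~Solovej, \emph{The second order correction to the ground state energy of the dilute Bose gas}, Ann. Henri Poincar\'e 21 (2020).
\bibitem{Br} M.~Brooks, \emph{Diagonalizing Bose gases in the Gross-Pitaevskii regime and beyond}, Comm. Math. Phys. 406 (2025).
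\bibitem{BOSS} M.~Brooks, J.~Oldenburg, D.~Saint Aubin and B.~Schlein, \emph{Third order upper bound for the ground state energy of the dilute Bose gas}, arXiv:2506.04153.
\bibitem{Dy} F.~J.~Dyson, \emph{Ground-state energy of a hard-sphere gas}, Phys. Rev. 106 (1957).
\bibitem{FS1} S.~Fournais and J.~P.~Solovej, \emph{The energy of dilute Bose gases}, Ann. of Math. 192 (2020).
\bibitem{FS2} S.~Fournais and J.~P.~Solovej, \emph{The energy of dilute Bose gases II: the general case}, Invent. Math. 232 (2023); arXiv:2108.12022.
\bibitem{GS} A.~Giuliani and R.~Seiringer, \emph{The ground state energy of the weakly interacting Bose gas at high density}, J. Stat. Phys. 135 (2009).
\bibitem{HO} M.~Hoffmann-Ostenhof and T.~Hoffmann-Ostenhof, \emph{``Schr\"odinger inequalities'' and asymptotic behavior of the electron density of atoms and molecules}, Phys. Rev. A 16 (1977).
\bibitem{KKO} Yu.~Kondratiev, T.~Kuna and N.~Ohlerich, \emph{Spectral gap for Glauber type dynamics for a special class of potentials}, Electron. J. Probab. 18 (2013).
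\bibitem{KL} Yu.~Kondratiev and E.~Lytvynov, \emph{Glauber dynamics of continuous particle systems}, Ann. Inst. H. Poincar\'e Probab. Statist. 41 (2005).
\bibitem{LHY} T.~D.~Lee, K.~Huang and C.~N.~Yang, \emph{Eigenvalues and eigenfunctions of a Bose system of hard spheres and its low-temperature properties}, Phys. Rev. 106 (1957).
\bibitem{LN} M.~Lewin and P.~T.~Nam, \emph{Positive-density ground states of the Gross-Pitaevskii equation}, arXiv:2310.03495.
\bibitem{LNSS} M.~Lewin, P.~T.~Nam, S.~Serfaty and J.~P.~Solovej, \emph{Bogoliubov spectrum of interacting Bose gases}, Comm. Pure Appl. Math. 68 (2015).
\bibitem{LY} E.~H.~Lieb and J.~Yngvason, \emph{Ground state energy of the low density Bose gas}, Phys. Rev. Lett. 80 (1998).
\bibitem{NZ} X.~X.~Nguyen and H.~Zessin, \emph{Integral and differential characterizations of the Gibbs process}, Math. Nachr. 88 (1979).
\bibitem{RC} L.~Reatto and G.~V.~Chester, \emph{Phonons and the properties of a Bose system}, Phys. Rev. 155 (1967).
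\bibitem{RT} L.~Reichmann and A.~Triay, \emph{On the spherical symmetry and finite-range assumptions of the interaction potential in the low energy study of dilute Bose gases}, arXiv:2607.00859.
\bibitem{YY} H.-T.~Yau and J.~Yin, \emph{The second order upper bound for the ground energy of a Bose gas}, J. Stat. Phys. 136 (2009).
\end{thebibliography}
\end{document}
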